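\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\f{\mathbf f}
\def\H{\mathbf H}
\def\M{\mathrm M}
\def\A{\mathcal A}
\def\eps{\varepsilon}
\def\th{\vartheta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Singular entire graphs of codimension two]{Singular entire graphs of codimension two for integrands close to the area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct nonlinear Lipschitz maps $\f:\R^m\to\R^2$, $m\ge4$, homogeneous of degree one, whose graphs are stationary for elliptic integrands arbitrarily close to the area in the smooth topology. The integrand can be an explicit polynomial, or the Hausdorff measure of a norm arbitrarily close to the euclidean one. Thus the regularity and Liouville theorems of \textsc{De Giorgi} and \textsc{Moser} for Lipschitz graphs fail in codimension two in every neighborhood of the area functional. The case of the area itself is not decided.
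\end{abstract}
\maketitle

\section*{Introduction and summary}

By the work of \textsc{De Giorgi} and \textsc{Moser} \cite{Moser}, an entire Lipschitz graph of codimension one that is stationary for the area, or for any other smooth elliptic integrand, is a hyperplane. \textsc{Lawson} and \textsc{Osserman} \cite{LO} showed that this fails in codimension three: there is a singular minimal cone which is the graph of a Lipschitz map $\R^4\to\R^3$. For the area there is no such cone of dimension at most three \cite{Barbosa,FC}.

Codimension two lies between these results, and it matters for the mean curvature flow. \textsc{Savas-Halilaj} and \textsc{Smoczyk} \cite{SS} bound the curvature of evolving entire graphs of codimension two by a blow-up argument, which ends with a \textsc{Bernstein} theorem. For the area decreasing maps that they consider, this theorem is known \cite{Wang}; see also \cite{DJX,TW}. The preprint \cite{AJ}, quoted in \cite{SS}, asserts it for all graphs of codimension two with bounded slope. We know of no published proof of this assertion, and we neither use it nor refute it.

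We show that the rigidity of Lipschitz graphs in codimension two, if true for the area, is destroyed by arbitrarily small perturbations. A positive smooth function $\Phi$ on the Grassmannian of unoriented $m$-planes in $\R^{m+2}$ defines the translation invariant functional
$$\A_\Phi(\M)=\int_\M\Phi(T\M)\,d\mu .$$
Write $\R^{m+2}=\C^3\times\R^{m-4}$, $m\ge4$. For an $m$-plane $P$ let $\pi_j(P)$ be the trace of the product of the orthogonal projections onto $P^\perp$ and onto the $j$-th complex axis. We prove that, for every small $t>0$, the integrand
$$\Phi_t=1+t\,\pi_1\pi_2$$
has a singular stationary cone which is the graph of a Lipschitz map $\R^m\to\R^2$. The same holds for the $m$-dimensional Hausdorff measure of the norm
$$\|X\|_t=\bigl(|X|^4+t\,|z_1|^2|z_2|^2\bigr)^{1/4}.$$
Both statements follow from Theorem \ref{main}, which applies to every family $\Phi_t=1+t\varphi+O(t^2)$ with certain symmetries, provided one explicit integral of $\varphi$ is positive. If that integral is negative, the cones exist for $t<0$.

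The mechanism is the following. The cones have large slope and resemble $\{z_1z_2=0\}\times\C$, with the two sheets joined by a thin neck modelled on $\{z_1z_2=c\}$. The neck is holomorphic, so it has the same renormalized area as the pair of planes \cite{Morgan}. Our integral measures the first order effect of $\varphi$ on this tie. If the neck becomes more expensive than the planes, a stationary cone appears.

To our knowledge these are the first singular Lipschitz graphs of codimension two for integrands near the area. The closest examples are the singular Lipschitz minimizers $\R^3\to\R^2$ of \textsc{Mooney} and \textsc{Savin} \cite{MS}, for a convex functional built around the example. Near the area, \textsc{De Rosa} and \textsc{Tione} \cite{DT} proved regularity almost everywhere for stationary Lipschitz graphs. In codimension one, even the \textsc{Bernstein} theorem without a slope bound survives small perturbations in dimensions up to seven \cite{CL}. Reduction by symmetry followed by shooting is a classical method \cite{HL}. It recently produced a graphical special Lagrangian cone of codimension five \cite{BOS}. The computation in Section \ref{sec4} is an instance of \textsc{Melnikov}'s method.

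The result falls short of the question for the area itself. We have no bound for the Lipschitz constants as $t\to0$, so no euclidean minimal cone is obtained in the limit. We also do not claim that the cones are minimizing, or that they are limits of smooth entire solutions.

In Sections \ref{sec1} and \ref{sec2} we derive an ordinary differential equation and study its singular points. Section \ref{sec3} shows that its solutions stay graphical, Section \ref{sec4} treats the neck, and Section \ref{sec5} contains the main theorem. In the appendix the same argument gives a minimal graph of codimension two, for the usual area, over a Ricci flat cone.

\section{Equivariant cones}\label{sec1}

A Lipschitz graph $\M$ is \emph{$\Phi$-stationary} if the first variation of $\A_\Phi$ vanishes for all compactly supported smooth vector fields $X$. This first variation has the form
\begin{equation}\label{first}
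\int_\M\langle B_\Phi(T\M),DX\rangle\,d\mu
\end{equation}
with a smooth matrix valued function $B_\Phi$. Where $\M$ is smooth it equals $-\int\langle\H_\Phi,X\rangle\,d\mu$ for a normal vector field $\H_\Phi$.

If $\Phi$ is $C^2$-close to $1$, then $\Phi+\Phi''>0$ along every circle of planes that contain a fixed $(m-1)$-plane and lie in a fixed $(m+1)$-plane. This is ellipticity. It means that the non-parametric integrand satisfies the strict \textsc{Legendre-Hadamard} condition at every slope.

Until the end of the proof of Theorem \ref{main} we take $m=4$, and we regard $\Phi$ as a function of the normal plane. We consider graphs over the $(z_1,z_2)$-space in $\C^3$.

\begin{definition}
A family of integrands $\Phi_t$, smooth in all variables, is \emph{admissible} if $\Phi_0=1$ and each $\Phi_t$ is invariant under the diagonal unitary matrices, under complex conjugation, and under the exchange of $z_1$ and $z_2$. We put $\varphi=\partial_t\Phi_t|_{t=0}$ and
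\begin{equation}\label{I}
I(\varphi)=\int_0^{\pi/4}\frac{\varphi(N_\th)-\varphi(N_0)}{\sin^22\th}\,d\th,
\qquad N_\th=\C\cdot(\sin\th,\cos\th,0).
\end{equation}
\end{definition}

The integral converges because $\varphi(N_\th)$ is even in $\th$. From now on $\Phi=\Phi_t$ is admissible and $|t|\le t_0$. The constant $t_0>0$ will be decreased finitely many times.

To a surface $S\subset\{r\in\R^3:r_1,r_2>0\}$ we associate the $4$-manifold
$$\M(S)=\bigl\{(r_1e^{i\theta_1},r_2e^{i\theta_2},r_3e^{i(\theta_1+\theta_2)}):r\in S,\ \theta_1,\theta_2\in\R\bigr\}.$$
For $r$ off the coordinate axes and $\nu\in\R^3\setminus\{0\}$ set
$$\Omega=\sqrt{r_1^2r_2^2+r_2^2r_3^2+r_3^2r_1^2},\qquad w=\frac{(r_2r_3,\,r_1r_3,\,-r_1r_2)}{\Omega},$$
$$L(r,\nu)=\Omega\,|\nu|\,\Phi\bigl(\operatorname{span}_\R\{\nu,iw\}\bigr).$$

\begin{lemma}\label{reduce}
Let $\nu$ be a unit normal field of $S$, extended to a neighborhood. Then $\H_\Phi$ vanishes on $\M(S)$ if and only if
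\begin{equation}\label{EL}
\sum_j\partial_{r_j}\bigl(L_{\nu_j}(r,\nu(r))\bigr)=0\quad\text{on }S.
\end{equation}
\end{lemma}

\begin{proof}
At $r\in S$ the torus orbit has the tangent vectors $i(r_1,0,r_3)$ and $i(0,r_2,r_3)$. They are orthogonal to $\R^3$ and to $iw$, and they span a parallelogram of area $\Omega$. Hence the normal plane is spanned by $\nu$ and $iw$, and
$$\A_\Phi(\M(S))=4\pi^2\int_SL(r,\nu)\,d\mu.$$
The \textsc{Euler-Lagrange} equation of the right hand side is \eqref{EL}.

The field $\H_\Phi$ is equivariant under the torus and under conjugation. So at $r\in S$ it is a real normal vector, that is, a multiple of $\nu$. It therefore vanishes as soon as the first variation vanishes for all variations of $S$.
\end{proof}

Let $\sigma$ change the sign of a coordinate, or exchange the first two coordinates. Then $w(\sigma r)=\pm\sigma w(r)$, and admissibility gives
\begin{equation}\label{symL}
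L(\sigma r,\sigma\nu)=L(r,\nu)=L(r,-\nu).
\end{equation}

Now let $S$ be the cone over a curve in the unit sphere. We use the coordinates
$$r=\Bigl(\frac{\cos\th}{\cosh\tau},\frac{\sin\th}{\cosh\tau},\tanh\tau\Bigr),$$
in which the round metric is $(d\th^2+d\tau^2)/\cosh^2\tau$. Denote the associated orthonormal frame by $e_\th,e_\tau$. The tangent and the normal of the curve are
$$T=\cos\gamma\,e_\th+\sin\gamma\,e_\tau,\qquad \nu=\sin\gamma\,e_\th-\cos\gamma\,e_\tau.$$
If $'$ denotes the derivative with respect to arc length for $d\th^2+d\tau^2$, then
$$D_T\nu=(\gamma'\cosh\tau+\sinh\tau\cos\gamma)\,T.$$
Since $L_{\nu\nu}\nu=0$, and $\nu$ is constant along rays, \eqref{EL} becomes
\begin{equation}\label{ODE}
\th'=\cos\gamma,\qquad\tau'=\sin\gamma,\qquad\gamma'=K_t(\th,\tau,\gamma),
\end{equation}
where
\begin{equation}\label{K}
K_t=-\tanh\tau\cos\gamma-\frac{\mathcal H}{\cosh\tau},\qquad
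\mathcal H=\frac{\sum_jL_{r_j\nu_j}}{L_{\nu\nu}(T,T)}.
\end{equation}
The denominator of $\mathcal H$ is positive by ellipticity. For the area we have
\begin{equation}\label{K0}
K_0=\cos\gamma\,\partial_\tau\log\omega-\sin\gamma\,\partial_\th\log\omega,\qquad
\omega=\frac{\sqrt{\sinh^2\tau+\frac14\sin^22\th}}{\cosh^3\tau}.
\end{equation}

By \eqref{symL}, solutions of \eqref{ODE} are mapped to solutions by reversing the orientation and by each of the reflections
\begin{equation}\label{refl}
\th\mapsto-\th,\qquad\th\mapsto\pi/2-\th,\qquad\tau\mapsto-\tau .
\end{equation}
In particular the function
$$k_t(\th,\tau):=K_t(\th,\tau,\pi/2)=-K_t(\th,\tau,-\pi/2)$$
is even in $\tau$. It vanishes for $\th=\pi/4$, and for $\th=0$, $\tau\neq0$.

\section{Behavior near the coordinate axes}\label{sec2}

The system \eqref{ODE} degenerates at $(\th,\tau)=(0,0)$, which is the $r_1$-axis, and as $\tau\to\infty$, which is the $r_3$-axis. At these places we use, respectively, the coordinates
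$$(\th,\tau)=(\varrho\cos\alpha,\varrho\sin\alpha)\qquad\text{and}\qquad\eps=1/\sinh\tau .$$

\begin{lemma}\label{axes}
{\rm(a)} $K_t$ extends across $\eps=0$ to a smooth function of $(t,\eps,\th,\gamma)$ which is even in $\eps$. At $\eps=0$ it vanishes for $\gamma=\pm\pi/2$.

{\rm(b)} $\varrho K_t$ extends across $\varrho=0$ to a smooth function of $(t,\varrho,\alpha,\gamma)$. At $\varrho=0$ it vanishes for $\gamma=\alpha$.
\end{lemma}

\begin{proof}
(a) In cylindrical coordinates $r=(R\cos\th,R\sin\th,h)$, $h>0$, we have
$$\Omega=R\sqrt{h^2+R^2\sin^2\th\cos^2\th},\qquad
w=\frac{(h\sin\th,\,h\cos\th,\,-R\sin\th\cos\th)}{\sqrt{h^2+R^2\sin^2\th\cos^2\th}}.$$
Thus $L=R\tilde L$ with $\tilde L$ smooth across $R=0$. The derivatives $\partial_{r_j}$ are smooth combinations of $\partial_R$, $R^{-1}\partial_\th$ and $\partial_h$. Hence $R\mathcal H$ is smooth across $R=0$. On the unit sphere,
$$R=\frac{\eps}{\sqrt{1+\eps^2}},\qquad h=\frac1{\sqrt{1+\eps^2}},\qquad e_\tau=(-h\cos\th,-h\sin\th,R).$$
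So $K_t=-h\cos\gamma-R\mathcal H$ is smooth.

Replacing $\eps$ by $-\eps$ replaces $(r,\nu)$ by $(\sigma r,-\sigma\nu)$, where $\sigma=\operatorname{diag}(-1,-1,1)$. By \eqref{symL} this changes the sign of $\mathcal H$. Therefore $K_t$ is even in $\eps$.

At $R=0$ the vectors $\nu$ and $T$ lie in the $(r_1,r_2)$-plane. The terms of $R\mathcal H$ that contain $\partial_R\tilde L$ or $\partial_h\tilde L$ carry a factor $R$ and drop out. What remains of \eqref{ODE} is the \textsc{Euler-Lagrange} equation of
\begin{equation}\label{planar}
\int R\,\Phi\bigl(\operatorname{span}_\R\{\nu,i(\sin\th,\cos\th,0)\}\bigr)\,ds
\end{equation}
for curves in that plane, where now $(\log R)'=-\sin\gamma$.

Up to a constant, \eqref{planar} is the $\Phi$-area of the cylinder $\{(r_1e^{i\theta},r_2e^{-i\theta})\}\times\C$ per unit area of the last factor. A ray from the origin generates a linear subspace, and this is stationary for every integrand. Rays correspond to $\gamma=\pm\pi/2$, which proves (a).

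(b) Repeat the argument in cylindrical coordinates around the $r_1$-axis. The map $(\th,\tau)\mapsto(r_2,r_3)$ has the identity as its differential at the origin, so it lifts smoothly to polar coordinates. The limiting cylinders are now $\C\times\{(r_2e^{i\theta},r_3e^{i\theta})\}$. Again rays generate linear subspaces, and the outgoing rays are given by $\gamma=\alpha$.
\end{proof}

We shall use the following form of the unstable manifold theorem \cite{Fenichel}. Suppose a smooth vector field vanishes on a submanifold $E$, and its linearization transverse to $E$ has no eigenvalue on the imaginary axis. Then the local backward orbits that converge to a given $p\in E$ form a smooth manifold, tangent to the unstable eigenspace. These manifolds depend smoothly on $p$.

\begin{proposition}[Short time existence]\label{start}
For every $a\in[0,\pi/2]$ there is a unique solution of \eqref{ODE} that leaves the origin with $\alpha,\gamma\to a$. Along it, $\alpha$ and $\gamma$ are smooth functions of $(\varrho,a,t)$ for small $\varrho\ge0$.
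\end{proposition}

\begin{proof}
After multiplication by $\varrho$ the system becomes the smooth vector field
$$\dot\varrho=\varrho\cos(\gamma-\alpha),\qquad\dot\alpha=\sin(\gamma-\alpha),\qquad\dot\gamma=\varrho K_t,\qquad\dot t=0 .$$
By Lemma \ref{axes}(b) it vanishes on $E=\{\varrho=0,\ \gamma=\alpha\}$. For $t=\varrho=0$ formula \eqref{K0} gives $\varrho K_0=\sin(\alpha-\gamma)$. Hence the transverse eigenvalues are $1$ and $-2+O(t)$. The unstable eigenvector is transverse to the invariant set $\{\varrho=0\}$. So each unstable manifold is a curve parametrized by $\varrho$.
\end{proof}

We call this solution $c_{a,t}$. By \eqref{refl} and uniqueness, $c_{\pi/2,t}$ is the meridian $\th=0$, $\tau>0$.

\section{Preservation of the graphical property}\label{sec3}

The meridians $\th=\mathrm{const}$ act as barriers. They are almost solutions near the $r_3$-axis, so we have to check that the perturbation does not reverse the sign of $k_t$ there.

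\begin{lemma}\label{sign}
We have $k_t(\th,\tau)<0$ for all $0<\th<\pi/4$ and $\tau\in\R$.
\end{lemma}

\begin{proof}
It suffices to consider $\tau\ge0$. Put
$$Q_t=\frac{\sinh^2\tau+\frac14\sin^22\th}{\sin4\th}\;k_t .$$
By \eqref{K0} we have $Q_0\equiv-1/4$. Compactify the strip $[0,\pi/4]\times[0,\infty)$ by adding the segment $\eps=0$ and replacing the origin by the quarter circle $\varrho=0$. We claim that $Q_t$ extends to this compact set, continuously in all variables including $t$.

At points other than the origin with finite $\tau$, this holds because $k_t$ is smooth and vanishes for $\th=0$ and $\th=\pi/4$. Near $\eps=0$ the function $k_t$ is in addition even in $\eps$ and vanishes for $\eps=0$, by Lemma \ref{axes}(a). So it is $\eps^2\sin4\th$ times a smooth function. Near $\varrho=0$ the smooth function $\varrho k_t$ vanishes for $\alpha=\pi/2$. So $k_t$ is $\varrho^{-1}\cos\alpha=\th/\varrho^2$ times a smooth function.

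This proves the claim, and therefore $Q_t<0$ for small $|t|$.
\end{proof}

Near $\gamma=\pi/2$ we can write $K_t=k_t+\Psi_t\cos\gamma$ with a smooth function $\Psi_t(\eps,\th,\gamma)$. By \eqref{K0}, $\Psi_0=-2$ at $\eps=0$. Together with Lemma \ref{sign} this gives a constant $\eta\in(0,\pi/8)$ such that
\begin{equation}\label{repel}
K_t\le-\tfrac32\cos\gamma\qquad\text{if}\quad0\le\eps\le\eta,\quad0\le\th\le\tfrac\pi4,\quad\tfrac\pi2-\eta\le\gamma\le\tfrac\pi2 .
\end{equation}

\begin{proposition}[Global existence]\label{global}
For $0\le a<\pi/2$ the curve $c_{a,t}$ reaches $\th=\pi/4$, and $|\gamma|<\pi/2$ up to and including that point. The value $\Gamma(a,t)$ of $\gamma$ there depends continuously on $(a,t)$.
\end{proposition}

\begin{proof}
Initially $\th>0$ and $|\gamma|<\pi/2$. By Lemma \ref{sign} the vector field points into the region $|\gamma|<\pi/2$ as long as $0<\th<\pi/4$. So the curve stays in this region and $\th$ increases. Away from the origin the vector field is bounded, so the solution can be continued.

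Suppose $\th=\pi/4$ is never reached. Then $\cos\gamma=\th'$ is integrable and has bounded derivative, so $\cos\gamma\to0$. After the reflection $\tau\mapsto-\tau$ we may assume $\gamma\to\pi/2$. Then $\tau\to\infty$, and \eqref{repel} shows that $\gamma$ is eventually decreasing. This is impossible, since $\gamma<\pi/2$.

The meridian $\th=\pi/4$ is itself a solution. By uniqueness, $c_{a,t}$ meets it transversally. This also gives the continuity of $\Gamma$.
\end{proof}

\begin{lemma}\label{pos}
We have $\Gamma(\pi/4,t)>0$.
\end{lemma}

\begin{proof}
For $t=0$ the function $L=\Omega|\nu|$ is invariant under the exchange of the last two coordinates. So the plane $r_2=r_3$ is a solution, and $c_{\pi/4,0}$ is the curve $\sinh\tau=\sin\th$. Its slope at $\th=\pi/4$ is positive. The claim follows by continuity in $t$.
\end{proof}

\section{Asymptotics of the neck}\label{sec4}

We now study the invariant set $\eps=0$. There $\nu=(\cos(\th+\gamma),\sin(\th+\gamma),0)$, and we write $\Phi(\th,\gamma)$ for the value of $\Phi$ in \eqref{planar}. The symmetries \eqref{symL} give
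\begin{equation}\label{symPhi}
\Phi(-\th,\pi-\gamma)=\Phi(\th,\gamma)=\Phi(\pi/2-\th,-\gamma).
\end{equation}
The $\nu$-gradient of the planar integrand is $R(\Phi\nu+\Phi_\gamma T)$. Its radial and angular components are
$$R(\Phi\cos\gamma-\Phi_\gamma\sin\gamma)\quad\text{and}\quad R(\Phi\sin\gamma+\Phi_\gamma\cos\gamma).$$
So for $\gamma=\gamma(\th)\in(-\pi/2,\pi/2)$ the planar equation reads
\begin{equation}\label{neck}
\frac d{d\th}\bigl(\Phi\sin\gamma+\Phi_\gamma\cos\gamma\bigr)+2\bigl(\Phi\cos\gamma-\Phi_\gamma\sin\gamma\bigr)=0 .
\end{equation}
This is equivalent to $d\gamma/d\th=K_t/\cos\gamma$. By Lemma \ref{axes}(a), the right hand side is smooth also at $\gamma=\pi/2$, and it equals $-2$ for $t=0$.

Let $\gamma_t:[0,\pi/4]\to\R$ be the solution with $\gamma_t(0)=\pi/2$. It depends smoothly on $t$, it is strictly decreasing, and it stays above $-\pi/4$. The unperturbed solution
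$$\gamma_0=\pi/2-2\th$$
describes the hyperbolas $r_1r_2=c$, and hence the complex curves $z_1z_2=c$.

\begin{lemma}\label{melnikov}
We have $\gamma_t(\pi/4)=-2I(\varphi)\,t+O(t^2)$.
\end{lemma}

\begin{proof}
Along $\gamma_0$ we have $\nu=(\sin\th,\cos\th,0)$, so the normal plane is $N_\th$. Put
$$p(\th)=\varphi(\th,\gamma_0(\th))=\varphi(N_\th),\qquad q(\th)=\varphi_\gamma(\th,\gamma_0(\th)),\qquad g=\partial_t\gamma_t|_{t=0}.$$
Differentiating \eqref{neck} at $t=0$ and using $d\gamma_0/d\th=-2$ gives
$$\cos\gamma_0\,\frac{dg}{d\th}+\sin\gamma_0\,\frac{dp}{d\th}+\cos\gamma_0\,\frac{dq}{d\th}=0 .$$
Here $\tan\gamma_0=\cot2\th$ and $g(0)=0$. Moreover $q(0)=q(\pi/4)=0$ by \eqref{symPhi}. Since $p-p(0)=O(\th^2)$, integration by parts yields
$$g(\pi/4)=-\int_0^{\pi/4}\frac{dp}{d\th}\cot2\th\,d\th=-2\int_0^{\pi/4}\frac{p-p(0)}{\sin^22\th}\,d\th=-2I(\varphi).\qedhere$$
\end{proof}

\begin{proposition}[Convergence to the neck]\label{limit}
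For fixed $t$ we have
$$\lim_{a\to\pi/2}\Gamma(a,t)=\gamma_t(\pi/4).$$
\end{proposition}

\begin{proof}
Let $0<\eta_1<\eta$. The curve $c_{\pi/2,t}$ is the meridian $\th=0$, along which $\eps\to0$. By continuous dependence and Proposition \ref{global}, for $a$ close to $\pi/2$ the curve $c_{a,t}$ passes through a point with
$$0<\eps\le\eta_1,\qquad0<\th\le\eta_1,\qquad\pi/2-\eta_1<\gamma<\pi/2 .$$
From this point on, until $\gamma=\pi/2-\eta$, the variable $\eps$ decreases and $d\gamma/d\th\le-3/2$ by \eqref{repel}. Consequently, for every $\zeta\in[\eta_1,\eta]$ the curve meets the level $\gamma=\pi/2-\zeta$ at a point with
\begin{equation}\label{trap}
0<\eps\le\eta_1,\qquad0<\th\le2\zeta .
\end{equation}

Take any sequence $a_j\to\pi/2$. Since $\eta_1$ is arbitrary, after passing to a subsequence the points on the level $\gamma=\pi/2-\eta$ converge to a point with $\eps=0$ and $\th=\th_*$. On each interval $[\pi/2-\eta,\pi/2-\zeta]$ we may use $\gamma$ as the independent variable, by \eqref{repel}. Continuous dependence and \eqref{trap} show that the orbit through the limit point meets $\gamma=\pi/2-\zeta$ at some $\th\in[0,2\zeta]$, for every $\zeta\in(0,\eta)$.

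This orbit lies in $\eps=0$, solves \eqref{neck}, and tends to $(\th,\gamma)=(0,\pi/2)$. So it is the graph of $\gamma_t$.

Finally, $|\gamma_t|<\pi/2$ on $[\th_*,\pi/4]$. Hence the system
$$\frac{d\eps}{d\th}=-\eps\sqrt{1+\eps^2}\,\tan\gamma,\qquad\frac{d\gamma}{d\th}=\frac{K_t}{\cos\gamma}$$
is regular along this part of the orbit. Continuous dependence gives $\Gamma(a_j,t)\to\gamma_t(\pi/4)$.
\end{proof}

\section{Existence of singular cones}\label{sec5}

\begin{theorem}[Singular cones]\label{main}
Let $\Phi_t$ be an admissible family with $I(\varphi)>0$. Then for every sufficiently small $t>0$ there is a Lipschitz map $\f:\R^4\to\R^2$ with the following properties.
\begin{enumerate}
\item The graph of $\f$ is $\Phi_t$-stationary in $\R^6$.
\item $\f$ is positively homogeneous of degree one and smooth on $\R^4\setminus\{0\}$.
\item $\f$ is not differentiable at the origin.
\end{enumerate}
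If $I(\varphi)<0$, the same holds for every $t<0$ sufficiently close to zero.
\end{theorem}

\begin{proof}
The last statement follows from the first by replacing $t$ with $-t$. So let $I(\varphi)>0$ and let $t>0$ be small. By Lemma \ref{melnikov} and Proposition \ref{limit}, $\Gamma(a,t)<0$ for $a$ close to $\pi/2$. By Lemma \ref{pos} and Proposition \ref{global} there is $a\in(\pi/4,\pi/2)$ with
$$\Gamma(a,t)=0 .$$
The curve $c_{a,t}$ then meets the meridian $\th=\pi/4$ orthogonally. By \eqref{refl} and uniqueness it continues as its own mirror image. It is therefore a graph $\sinh\tau=u(\th)$, where
$$u(0)=0,\qquad\frac{du}{d\th}(0)=\tan a>0,\qquad u(\pi/2-\th)=u(\th).$$
Since $\cos a>0$, Proposition \ref{start} shows that $u$ is smooth on the closed interval $[0,\pi/2]$. Hence so is $U=u/(\sin\th\cos\th)$. Define
\begin{equation}\label{f}
\f(z_1,z_2)=U(\th)\,\frac{z_1z_2}{|z|},\qquad\tan\th=\frac{|z_2|}{|z_1|}.
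\end{equation}
Over $\{z_1z_2\neq0\}$ the graph of $\f$ is $\M(S)$, where $S$ is the cone over our curve. By Lemma \ref{reduce}, $\H_\Phi=0$ there.

Near a point with $z_2=0\neq z_1$, the map $\f$ has the form $z_2\,G(z_1,|z_2|)$ with $G$ smooth. So it is of class $C^{1,1}$ there. The same holds near points with $z_1=0\ne z_2$. By homogeneity, $\f$ is Lipschitz on $\R^4$.

The set $\{z_1z_2=0\}$ has codimension two in $\R^4$. Thus there are smooth functions $0\le\chi_j(z)\le1$ that vanish near it, tend to $1$ almost everywhere, and satisfy $D\chi_j\to0$ in $L^1_{\rm loc}$. The integral \eqref{first} vanishes for the field $\chi_jX$. Letting $j\to\infty$ proves (1).

In particular $\f$ is a weak solution of the \textsc{Euler-Lagrange} system of a smooth integrand that satisfies the strict \textsc{Legendre-Hadamard} condition. Weak solutions of class $C^{1,1}$ of such a system are smooth \cite[Chapter 6]{Morrey}. This gives (2).

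Finally, $\f$ is homogeneous of degree one, even, and not identically zero. So it is not linear, and (3) follows.
\end{proof}

\begin{corollary}\label{examples}
Let $m\ge4$ and let $t>0$ be sufficiently small. Consider on $\R^{m+2}=\C^3\times\R^{m-4}$ either
\begin{enumerate}
\item[\rm(a)] the integrand $1+t\pi_1\pi_2$, or
\item[\rm(b)] the $m$-dimensional Hausdorff measure of the norm $\bigl(|X|^4+t|z_1|^2|z_2|^2\bigr)^{1/4}$.
\end{enumerate}
Then there is a stationary cone which is the graph of a nonlinear Lipschitz map $\R^m\to\R^2$. Its singular set is an $(m-4)$-plane.
\end{corollary}

\begin{proof}
Restrict the integrand to the planes that contain $\R^{m-4}$. In both cases this gives an admissible family on $\C^3$. In case (a),
$$\pi_1=2\sin^2\th\quad\text{and}\quad\pi_2=2\cos^2\th\quad\text{on } N_\th^\perp .$$
Thus $\varphi(N_\th)=\sin^22\th$ and $I(\varphi)=\pi/4$.

In case (b) the unit ball is strictly convex for small $t$. By \textsc{Busemann}'s formula \cite{Busemann}, the density of the Hausdorff measure on a plane $P$ is the volume of the euclidean unit ball of $P$ divided by the volume of $P\cap\{\|X\|_t\le1\}$. In other words, $\Phi_t(P)^{-1}$ is the mean of $\|X\|_t^{-m}$ over the euclidean unit sphere of $P$. So $\varphi(P)$ is $m/4$ times the mean of $|z_1|^2|z_2|^2$.

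On $N_\th^\perp$ we have $(z_1,z_2)=\xi\,(\cos\th,-\sin\th)$ with $\xi\in\C$. The mean of $|\xi|^4$ over the unit sphere is $8/(m(m+2))$. Therefore
$$\varphi(N_\th)=\frac{\sin^22\th}{2(m+2)},\qquad I(\varphi)=\frac{\pi}{8(m+2)}>0 .$$

Let $\M$ be the cone of Theorem \ref{main}. On the smooth part of $\M\times\R^{m-4}$ the field $\H_\Phi$ is normal and invariant under translations along $\R^{m-4}$. Testing with fields of the form $\chi(x)X(z)$, where $x\in\R^{m-4}$, shows that it equals the corresponding field of $\M$. So it vanishes. The singular set is removable by the cut-off argument used above.
\end{proof}

\begin{remark}
The graph of \eqref{f} is a time-independent weak solution of the gradient flow of $\A_{\Phi_t}$. Hence, for these integrands, Lipschitz solutions of the graphical flow in codimension two need not become smooth, and entire stationary Lipschitz graphs need not be planes. A proof of either statement for the area must use a property that the integrands in Corollary \ref{examples} do not have.
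\end{remark}

\section*{Appendix}

Here we keep the area functional and replace the euclidean base by a Ricci flat cone. The conifold $Y=(0,\infty)\times T^{1,1}$ is a Ricci flat K\"ahler cone of real dimension six \cite{CO}. Its link carries the homogeneous metric
$$\tfrac19(d\psi+\cos\chi\,d\phi+\cos\tilde\chi\,d\tilde\phi)^2+\tfrac16(d\chi^2+\sin^2\chi\,d\phi^2)+\tfrac16(d\tilde\chi^2+\sin^2\tilde\chi\,d\tilde\phi^2).$$
The map $(\chi,\phi)$ is a Riemannian submersion onto the round sphere of radius $b=1/\sqrt6$. Its fibers are three-dimensional and have constant volume.

\begin{theorem}
There is a non-zero smooth map $\f:Y\to\R^2$, homogeneous of degree one and hence of bounded gradient, whose graph is minimal in $Y\times\R^2$.
\end{theorem}

\begin{proof}
Let $R$ be the radial coordinate of $Y$, put $\th=b\chi$, and consider
$$\f=R\sinh\tau(\th)\,e^{i\phi}.$$
Since the fibers have constant volume, the minimal surface system descends to the cone over the sphere, with a weight depending only on $R$. As in Lemma \ref{reduce}, it then reduces to the stationarity of the volume of the link of the graph. Up to a constant this volume is
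$$\int\omega\sqrt{d\th^2+d\tau^2},\qquad\omega=\frac{\sqrt{\sinh^2\tau+b^2\sin^2\chi}}{\cosh^5\tau}.$$
So we obtain \eqref{ODE}, with $K$ given by the first formula in \eqref{K0} for this $\omega$. The mirror is now $\th=\pi b/2$.

We have $\omega\sim\varrho$ at the origin and $\partial_\th\omega>0$ for $0<\th<\pi b/2$. Moreover $K$ is smooth in $\eps$ and equals $-4\cos\gamma$ at $\eps=0$. The proofs of Propositions \ref{start}, \ref{global} and \ref{limit} therefore apply, with the neck $\gamma=\pi/2-4\th$. For the final angle $\Gamma(a)$ they give
$$\lim_{a\to\pi/2}\Gamma(a)=\frac\pi2-\frac{2\pi}{\sqrt6}\in\Bigl(-\frac\pi2,0\Bigr).$$

For $a=0$ the solution is $\tau\equiv0$. The function $v=\partial_a\tau|_{a=0}$ satisfies $v\sim b\chi$ as $\chi\to0$, and
$$v_{\chi\chi}+\cot\chi\,v_\chi-\frac v{\sin^2\chi}+\frac56\,v=0 .$$
Consequently,
$$\frac d{d\chi}\Bigl(\sin\chi\,(v_\chi\sin\chi-v\cos\chi)\Bigr)=\frac76\,v\sin^2\chi .$$
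It follows that $v/\sin\chi$ is positive and increasing, and $v_\chi(\pi/2)>0$. Thus $\Gamma(a)>0$ for small $a>0$, and $\Gamma$ has a zero in $(0,\pi/2)$. Reflection, the cut-off argument and elliptic regularity finish the proof as for Theorem \ref{main}.
\end{proof}

\end{document}
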